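\documentclass{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\CalL}{\mathcal{L}}
\newcommand{\CalK}{\mathcal{K}}
\newcommand{\CalN}{\mathcal{N}}
\newcommand{\CalO}{\mathcal{O}}
\newcommand{\CalS}{\mathcal{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\eps}{\varepsilon}
\newcommand{\win}{\omega_{\mathrm{in}}}
\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\re}{Re}

\title{Typical non-uniqueness for the two-dimensional Euler equations and their statistical solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
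\maketitle

\begin{abstract}
\noindent\textbf{Abstract:} We show that non-uniqueness is typical for the unforced Euler equations in the plane. For every $2<p<\infty$, the initial vorticities in $L^1\cap L^p$ from which several Lagrangian solutions emanate form a prevalent set. For large $p$, they contain an open and dense subset of $L^1\cap L^{p,\infty}$. Consequently, every initial distribution on $L^1\cap L^p$ has arbitrarily small translates whose statistical solutions are not unique, even at the level of time marginals. The same happens for certain centred Gaussian measures with full support. The proof adds one fixed array of unstable vortices to an arbitrary rough vorticity and follows a winding number through infinitely many scales.
\end{abstract}

\section{Introduction and main results}

We study the \emph{incompressible Euler equations} in the plane in vorticity form,
\begin{equation}\label{eq:euler}
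\partial_t\omega+\diverg(u\omega)=0,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},
\end{equation}
with data in $X^p:=L^1(\R^2)\cap L^p(\R^2)$. Solutions are unique for $p=\infty$ by Yudovich's theorem \cite{Yud}, and they exist for $1<p<\infty$ by the work of DiPerna and Majda \cite{DM}. For finite $p$, uniqueness was disproved by Vishik \cite{Vis} in the presence of a force, and by Bru\`e, Colombo and Kumar \cite{BCK} for $p$ close to $1$ on the torus. Very recently, Choi \cite{Choi}, Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2} and Coiculescu \cite{Coi} gave unforced counterexamples in the range $p>2$.

Statistical solutions describe the evolution of an ensemble of flows. One reason to study them is the hope that an ensemble can be predicted even when some of its members cannot. Working in the framework of Bronzi, Mondaini and Rosa \cite{BMR}, Wagner and Wiedemann \cite{WW} constructed statistical solutions with vorticity in $L^p$ and proved uniqueness of trajectory statistical solutions for $p=\infty$. For finite $p$, the question is whether the data with several solutions are negligible. The counterexamples above do not decide this, since they concern specially prepared data. Indeed, Galeati \cite{Gal} showed that uniqueness holds for Baire generic velocities in $L^2$, and his argument also applies in $X^p$.

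We call a datum \emph{wild} if, for every $T>0$, it has two solutions in $C([0,\infty);X^p)$ which do not agree on $[0,T]$. Our main results are the following three. Let $2<p<\infty$.
\begin{enumerate}[I)]
\item There is a compactly supported $\varpi\in X^p$, smooth away from the origin, such that
\[
g+\kappa\,\varpi(\cdot-x_0)
\]
is wild for \emph{every} $g\in X^p$, every real $\kappa\neq0$ and every Lebesgue point $x_0$ of $|g|^p$. Such a datum has a continuum of solutions (Theorem \ref{thm:main}).
\item Almost every datum in $X^p$ is wild in the sense of prevalence. If $p$ is large, the wild data contain an open and dense subset of $L^1\cap L^{p,\infty}$ (Theorem \ref{thm:typical}).
\item Every Borel probability measure on $X^p$ has arbitrarily small translates which are carried by wild data. There are also centred Gaussian measures with full support which are carried by wild data. On every time interval, each of these measures is the initial distribution of two trajectory statistical solutions with different time marginals (Theorem \ref{thm:stat}).
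\end{enumerate}
All solutions in question are transported by measure preserving flows, and those constructed in I) are strong limits of Yudovich solutions.

The function $\varpi$ is a sum of copies of one unstable radial vortex with zero circulation. The $n$-th copy has size $\ell^n$ and strength $\Lambda^n$. A copy induces no velocity outside its support until its instability develops. Its quadrupole moment then strains the next larger copy and passes on the orientation of the unstable mode. The relative size of this signal does not depend on $n$. The relative size of $g$, in contrast, tends to zero at a Lebesgue point, and we show that it remains small along the flow for as long as it matters.

The idea that uncertainty can travel up from arbitrarily small scales in finite time goes back to Lorenz \cite{Lor}, and cascades of instabilities underlie all of \cite{Choi,HQSZ1,HQSZ2,Coi}. The papers \cite{Choi,HQSZ1} transmit the signal by quadrupole moments, as we do. The datum in \cite{Coi} is radial, and \cite{HQSZ2} treats stationary arrays of neutral vortices. Our $\varpi$ is such an array, and we claim no novelty for the non-uniqueness of an array by itself.

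In these works, one of the two solutions stays at or near an unstable equilibrium on all scales. This is achieved by stationarity or by tuning the datum, and nothing suggests that such a solution survives the addition of an arbitrary $g$. We do not look for one. In all our solutions the instability develops on every small scale, and the solutions differ in its orientation. Errors in the orientation may accumulate over infinitely many scales, but they do not change a winding number. To our knowledge, this gives the first set of wild data for $p>2$ that is large in a measure theoretic or topological sense.

After two preliminary subsections, Section \ref{sec:vortex} treats a single vortex, Section \ref{sec:array} proves I), and Section \ref{sec:stat} derives II) and III).

\subsection{Preliminaries on the Euler equations}

We identify $\R^2$ with $\C$, so that $\overline{K(x)}=1/(2\pi i x)$. We write $B_r=B_r(0)$, and for compactly supported $f$ we set
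\[
P[f]=\int x f(x)\,dx,\qquad Q[f]=\int x^2f(x)\,dx,
\]
where $x^2$ is the complex square. Throughout, $2<p<\infty$.

\begin{defi}
A solution is a function $\omega\in C([0,\infty);X^p)$ which satisfies \eqref{eq:euler} in the sense of distributions.
\end{defi}

The velocity of a solution is bounded by $C_p\|\omega\|_{X^p}$ and has its gradient in $L^p$. We use the following classical facts \cite{Yud,DM,DL}.

\begin{thm}\label{thm:classical}
\begin{enumerate}[i)]
\item Every $\win\in X^p$ is the datum of a solution. If $\win$ is bounded, the solution is unique and its flow consists of measure preserving homeomorphisms.
\item If $u$ is the velocity of a solution, then $\partial_tf+\diverg(uf)=0$ has exactly one solution in $L^\infty_{loc}([0,\infty);X^p)$ for each datum in $X^p$. It is transported by the regular Lagrangian flow of $u$, which preserves measure.
\item If $\omega^N$ are solutions and $\omega^N(0)\to\win$ in $X^p$, then a subsequence converges in $C([0,T];X^p)$, for all $T$, to a solution with datum $\win$. Along this subsequence, the solutions in ii) with a fixed datum converge in the same sense.
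\end{enumerate}
\end{thm}

Let $m(s)=s(1+\log^+(1/s))$. Suppose that $f,\tilde f$ are the images of $f_0\in L^1\cap L^\infty$ under two measure preserving maps which differ by at most $d$ on the support of $f_0$. Then
\begin{equation}\label{eq:LL}
\begin{split}
|K*f(x)-K*f(y)|&\le C\|f_0\|_{L^1\cap L^\infty}\,m(|x-y|),\\
\|K*(f-\tilde f)\|_{L^\infty}&\le C\|f_0\|_{L^1\cap L^\infty}\,m(d),
\end{split}
\end{equation}
see \cite[Chapter 2]{MP}. Both estimates follow by splitting the convolution at distance $2|x-y|$ or $2d$ from the singularity. Together with Osgood's lemma, they show that the flow depends continuously on a datum in $L^1\cap L^\infty$.

\subsection{Preliminaries on statistical solutions and prevalence}

For $T>0$ and $\win\in X^p$, let $\CalS_T(\win)\subset C([0,T];X^p)$ consist of the restrictions of all solutions with datum $\win$. By Theorem \ref{thm:classical}, this set is non-empty and compact, and it depends upper semicontinuously on $\win$.

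\begin{defi}[\cite{BMR,WW}]
A trajectory statistical solution on $[0,T]$ with initial distribution $\mu$ is a Borel probability measure $\rho$ on $C([0,T];X^p)$ which is carried by solutions and whose marginal at time $0$ is $\mu$.
\end{defi}

If $\int\|\win\|_{X^p}^2\,d\mu<\infty$, the time marginals $\rho_t$ satisfy the Foias--Liouville equation and form a statistical solution in phase space \cite{BMR}.

The standard translation invariant meaning of ``almost every'' in infinite dimensions is the following.

\begin{defi}[\cite{Chr,HSY}]
A Borel subset $E$ of a separable Banach space $X$ is prevalent if there is a compactly supported probability measure $\nu$ on $X$ such that $\nu(\{h:g+h\in E\})=1$ for every $g\in X$.
\end{defi}

Prevalent sets are dense and are stable under countable intersections. In finite dimensions they are the sets of full Lebesgue measure.

\section{An unstable vortex without exterior field}\label{sec:vortex}

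In this section we construct the vortex from which $\varpi$ is built and describe how it leaves equilibrium. Let $\A=\{1/2\le|x|\le2\}$. For $q\in\C$, let $S_q$ be the linear strain field given by $\overline{S_q(x)}=iqx$.

\subsection{The linearized equation}

A radial $V\in C_c^\infty(B_2)$ is a stationary solution with velocity $\Theta(|x|)x^\perp$. If $\int V=0$, this velocity vanishes outside $B_2$. In polar coordinates $(r,\theta)$, the linearization at $V$ is
\[
\CalL w=-\Theta\,\partial_\theta w-(K*w)\cdot\nabla V,\qquad w\in L^2(B_2).
\]
We smooth a piecewise constant shielded vortex, whose instability is classical \cite{Fl}. A similar smoothing is used in \cite{CFMS}. The point here is that a single quadrupolar mode dominates all others.

\begin{lem}\label{lem:linear}
There are a radial $V\in C_c^\infty(B_2)$ with $\int V=0$, a number $\lambda$ with $\re\lambda=1$, a smooth function $\varphi=\varphi_2(r)e^{2i\theta}$ and a bounded linear functional $\fa$ on $L^2(B_2)$ with the following properties.
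\begin{enumerate}[i)]
\item $\nabla V$ and $\varphi$ are supported in $\{0.9\le|x|\le1.8\}$.
\item $\CalL\varphi=\lambda\varphi$, $\fa(\varphi)=1$ and $\fa\circ e^{t\CalL}=e^{\lambda t}\fa$. Moreover, $\fa$ vanishes on all angular modes other than $e^{2i\theta}$.
\item For real $w$ and $t\ge0$,
\[
\big\|e^{t\CalL}\big(w-2\re(\fa(w)\varphi)\big)\big\|_{L^2}\le Ce^{2t/3}\|w\|_{L^2}.
\]
\item $Q[\bar\varphi]\ne0$. Setting $\fb(F)=-\fa(F\cdot\nabla V)$, we have $\fb(S_q)=c_*q$ for a constant $c_*\ne0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $j_\eta(r)=\eta^{-1}j(r/\eta)$ be a non-negative mollifier on $\R$. Define the compactly supported function $V$ by
\[
V'(r)=-c_\eta\,j_\eta(r-1)+j_\eta(r-\sqrt3),
\]
with $c_\eta$ chosen such that $\int r^2V'\,dr=0$. Then $\int V=0$. As $\eta\to0$, we have $c_\eta\to3$, and $\Theta$ tends uniformly to $1$ on the inner layer and to $0$ on the outer layer.

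The operator $\CalL$ is a compact perturbation of the generator of a unitary group. Hence its spectrum in $\{\re z>0\}$ consists of isolated eigenvalues of finite multiplicity. Each half plane $\{\re z\ge c\}$, $c>0$, contains only finitely many of them, and on the complement of their spectral subspaces the semigroup is $O(e^{ct})$, see \cite[Proposition IV.2.12, Theorem V.3.1]{EN}.

The operator preserves angular modes and vanishes on radial functions. Negative modes are conjugate to positive ones. For $k\ge1$, the eigenvalue equation shows that generalized eigenfunctions with $\re z>0$ are smooth and of the form $-r^{-1}V'(r)h(r)e^{ik\theta}$. On such functions, $\CalL$ acts as $h\mapsto-iT_kh$, where
\[
T_kh(r)=k\Theta(r)h(r)+\frac12\int\Big(\frac{\min(r,s)}{\max(r,s)}\Big)^kh(s)V'(s)\,ds .
\]
Growth rates are therefore imaginary parts of eigenvalues of $T_k$ on $L^2(|V'|\,dr)$.

Split this space according to the two layers. As $V'$ has one sign on each layer, the diagonal blocks of $T_k$ are self-adjoint. For all $k\ge3$, the off-diagonal part has norm at most
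\[
\frac12\sqrt{c_\eta}\,\Big(\frac{1+\eta}{\sqrt3-\eta}\Big)^3,
\]
which tends to $1/6$. This bounds the growth rates of these modes.

For $k=1,2$, rescale both layers to unit width. Then $T_k$ converges in norm as $\eta\to0$. The limit multiplies by a real constant those functions which live on one layer and have zero $j$-mean. On functions which are constant on each layer, it acts by
\[
M_1=\frac12\begin{pmatrix}-1&1/\sqrt3\\-\sqrt3&1\end{pmatrix},\qquad
M_2=\frac12\begin{pmatrix}1&1/3\\-1&1\end{pmatrix},
\]
respectively. The matrix $M_1$ is nilpotent, and $M_2$ has the eigenvalues $\frac12\pm\frac{i}{2\sqrt3}$. Thus, for small $\eta$, the operator $T_2$ has a simple eigenvalue near $\frac12+\frac{i}{2\sqrt3}$ with an eigenfunction $h_*$ near $(1,i\sqrt3)$. All other growth rates for $k\geq1$ are at most $0.6$ times its imaginary part, because $\frac16<0.6\cdot\frac1{2\sqrt3}$. We multiply $V$ by a constant to make the largest growth rate equal to $1$, and we let $w\mapsto\fa(w)\varphi$ be the Riesz projection in the mode $e^{2i\theta}$. This proves i)--iii).

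Before this normalization, $\int r^2h_*V'\,dr\to-3+3i\sqrt3\neq0$, which gives $Q[\bar\varphi]\neq0$. The $e^{2i\theta}$-component of $-S_q\cdot\nabla V$ corresponds to $h=iqr^2/2$. Since $T_2$ is symmetric for the bilinear form $\int h\tilde hV'\,dr$, the projection of this $h$ has the coefficient
\[
\frac{iq}{2}\,\frac{\int r^2h_*V'\,dr}{\int h_*^2V'\,dr}.
\]
This proves iv).
\end{proof}

\subsection{The nonlinear equation}

The next proof combines a semigroup bound in $L^2$ with an energy estimate in a higher norm, in the manner of Bardos, Guo and Strauss \cite{BGS}.

\begin{lem}\label{lem:forced}
There is $\delta_0>0$ such that the following holds. Let $F$ be a divergence-free field, continuous in time and smooth in space, and let
\[
\partial_\tau\omega+(K*\omega+F)\cdot\nabla\omega=0,\qquad\omega(0)=V+2\re(a_0\varphi).
\]
Set $w=\omega-V$, $f(\tau)=\|F(\tau)\|_{C^4(B_2)}$ and
\[
G(\tau)=e^\tau\Big(|a_0|+\int_0^\tau e^{-s}f(s)\,ds\Big).
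\]
As long as $G(\tau)\le\delta_0$, the function $w(\tau)$ is supported in $\A$, $\|w(\tau)\|_{H^4}\le CG(\tau)$ and
\begin{equation}\label{eq:amp}
\Big|\fa(w(\tau))-e^{\lambda\tau}\Big(a_0+\int_0^\tau e^{-\lambda s}\fb(F(s))\,ds\Big)\Big|\le CG(\tau)^2 .
\end{equation}
\end{lem}

\begin{proof}
We have
\[
\partial_\tau w=\CalL w-F\cdot\nabla V-(K*w+F)\cdot\nabla w.
\]
For functions supported in $\A$ and $k\in\{3,4\}$, we use the equivalent $H^k$ norm
\[
|w|_k^2=\sum_{i+j\le k}\zeta^{2i}\|\partial_r^i\partial_\theta^jw\|_{L^2}^2 .
\]
The commutator of $\partial_r^i\partial_\theta^j$ with $\Theta\partial_\theta$ is $i\Theta'\partial_r^{i-1}\partial_\theta^{j+1}$ plus terms of lower order. Its leading part thus contributes at most $C\zeta|w|_k$ to the growth of $|w|_k$, and we fix $\zeta>0$ with $C\zeta\le\frac14$. The lower order terms and $(K*w)\cdot\nabla V$ contribute at most $C\|w\|_{H^{k-1}}\le\frac14|w|_k+C\|w\|_{L^2}$. The usual energy estimate for the remaining transport term gives
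\begin{equation}\label{eq:high}
\frac{d}{d\tau}|w|_4\le\frac12|w|_4+C\|w\|_{L^2}+Cf+C(|w|_4+f)|w|_4 .
\end{equation}

We may assume $G>0$, by increasing $|a_0|$ slightly in its definition. Suppose that $|w|_4\le MG$ on $[0,\tau]$ for some $M\geq1$, and that $w$ is supported in $\A$ there. Since $G(s)\le e^{s-\tau}G(\tau)$ for $s\le\tau$,
\[
\int_0^\tau e^{\tau-s}\|(K*w+F)\cdot\nabla w\|_{L^2}\,ds\le CM^2G(\tau)^2 .
\]
Lemma \ref{lem:linear} gives $\|e^{t\CalL}\|\le Ce^t$, so Duhamel's formula yields $\|w\|_{L^2}\le C(G+M^2G^2)$. Integrating \eqref{eq:high} gives the same bound for $|w|_4$. The distance of a particle in $B_2$ from the origin changes by at most $\int_0^\tau(C|w|_4+f)\,ds\le CMG(\tau)$. Both assumptions are therefore improved if $M$ is large and then $\delta_0$ is small. Finally, applying $\fa$ to Duhamel's formula gives \eqref{eq:amp}.
\end{proof}

We next need the strong unstable manifold of $V$. Such manifolds were constructed in greater generality by Lin and Zeng \cite{LZ}. We give a direct proof.

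\begin{lem}\label{lem:ancient}
For each $A\in\C\setminus\{0\}$ there is exactly one solution $W_A$ of \eqref{eq:euler}, defined for all times $\sigma\in\R$, such that for $\sigma\to-\infty$ the function $w=W_A-V$ is supported in $\A$ and
\[
\|w(\sigma)\|_{H^4}=O(e^\sigma),\qquad e^{-\lambda\sigma}\fa(w(\sigma))\to A .
\]
It satisfies $P[W_A]=0$. The function $Q_A(\sigma)=Q[W_A(\sigma)]$ satisfies
\begin{equation}\label{eq:equiv}
Q_A(\sigma)=e^{-i\vartheta}Q_1(\sigma+s)\qquad\text{if }A=e^{i\vartheta+\lambda s},\ \vartheta,s\in\R .
\end{equation}
Moreover, $Q_1(\sigma)=Q[\bar\varphi]e^{\bar\lambda\sigma}+O(e^{2\sigma})$ for $\sigma\to-\infty$, and $Q_1(\sigma)=O(\sigma^2)$ for $\sigma\to\infty$.
\end{lem}

\begin{proof}
For existence, apply Lemma \ref{lem:forced} with $F=0$ and $a_0=Ae^{-\lambda L}$, put $\tau=L+\sigma$, and let $L\to\infty$ along a subsequence. The limit is defined for very negative $\sigma$ and continues globally with $H^4$ regularity.

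For any solution with the stated properties, Duhamel's formula from $-\infty$ and Lemma \ref{lem:linear} give
\begin{equation}\label{eq:exp}
\|w(\sigma)-2\re(Ae^{\lambda\sigma}\varphi)\|_{L^2}=O(e^{2\sigma}).
\end{equation}
Let $v=w^1-w^2$ be the difference of two of them. Then $\|v\|_{L^2}=O(e^{2\sigma})$ and
\[
\partial_\sigma v=\CalL v-(K*w^1)\cdot\nabla v-(K*v)\cdot\nabla w^2.
\]
As in \eqref{eq:high}, and by Duhamel's formula,
\[
\frac{d}{d\sigma}|v|_3\le\frac12|v|_3+C\|v\|_{L^2}+Ce^\sigma|v|_3,\qquad
\|v(\sigma)\|_{L^2}\le Ce^{\sigma}\int_{-\infty}^\sigma|v(s)|_3\,ds .
\]
The first inequality shows that $Y=\sup_{\sigma\le\sigma_0}e^{-2\sigma}|v|_3$ is finite. Both together give $Y\le Ce^{\sigma_0}Y$. Hence $v=0$ for very negative times, and then for all times.

By uniqueness, a time shift by $s$ multiplies $A$ by $e^{\lambda s}$. A rotation by the angle $-\vartheta/2$ multiplies $A$ by $e^{i\vartheta}$ and $Q$ by $e^{-i\vartheta}$. This proves \eqref{eq:equiv}. The quantity $P$ is conserved and tends to $0$ at $-\infty$. The asymptotics of $Q_1$ follow from \eqref{eq:exp} and from the boundedness of the velocity.
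\end{proof}

We know nothing else about $W_1$ at positive times, and we will not need to. The function
\[
\CalK(z)=\int_\R e^{-z\sigma}Q_1(\sigma)\,d\sigma
\]
is holomorphic for $0<\re z<1$. It does not vanish identically, because $Q_1\not\equiv0$. We may therefore fix, for the rest of the article,
\begin{equation}\label{eq:Lambda}
\Lambda\in[10,11]\quad\text{with}\quad\CalK(\lambda/\Lambda)\ne0 .
\end{equation}

\section{Non-uniqueness in a rough background}\label{sec:array}

\subsection{The array and its approximation}

For small $\ell>0$, put
\[
\alpha=\frac{\log\Lambda}{\log(1/\ell)},\qquad D=(\log\ell)^2,\qquad\eps=\frac{3\Lambda\ell^4}{2\pi D^4}.
\]
Define $L>0$ by the condition that
\begin{equation}\label{eq:gamma}
\gamma:=c_*\Lambda^{-1}\CalK(\lambda/\Lambda)\,\eps\,e^{\lambda L(1-1/\Lambda)}
\end{equation}
has modulus one. As $\ell\to0$, we have $L/\log(1/\ell)\to4\Lambda/(\Lambda-1)\le40/9$. Thus, for small $\ell$,
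\begin{equation}\label{eq:sizes}
L=o(D),\qquad e^{-L}\ge\ell^{9/2}.
\end{equation}
Our array is
\begin{equation}\label{eq:array}
\varpi=\sum_{n\ge0}V_n,\qquad V_n(x)=\Lambda^nV(\ell^{-n}x-D).
\end{equation}
The supports of the $V_n$ are disjoint. Since $\Lambda=\ell^{-\alpha}$, we have $\varpi\in L^{2/\alpha,\infty}$, and the series converges in $X^p$ for $p<2/\alpha$.

Let $2<p<2/\alpha$, and let $g\in X^p$ satisfy
\begin{equation}\label{eq:morrey}
\limsup_{r\to0}\,r^\alpha\Big(\fint_{B_r}|g|^p\Big)^{1/p}<\beta .
\end{equation}
The number $\beta\in(0,1)$ will be chosen small in terms of $\ell$ and $p$ only. For $N\in\mathbb N$ and $\chi\in\R/2\pi\mathbb Z$, consider the Yudovich solution with datum
\begin{equation}\label{eq:data}
g\,1_{\{|g|\le N\}}+\sum_{n=0}^NV_n+2\Lambda^N\re\big(e^{i\chi-\lambda L}\varphi(\ell^{-N}x-D)\big).
\end{equation}
These data converge to $g+\varpi$ in $X^p$, uniformly in $\chi$.

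We transport each summand by the flow of the full velocity $u$. The first summand gives the \emph{background}, with velocity $u_g$. The summand $V_n$ gives \emph{level $n$}, with vorticity $\omega_n$ and velocity $u_n=K*\omega_n$. The last term of \eqref{eq:data} is counted as part of level $N$. Every level has zero circulation. Let $z(t)$ be the trajectory of the origin, and define the centre of level $n$ by
\[
\dot c_n=(u-u_n)(t,c_n),\qquad c_n(0)=D\ell^n .
\]

In the \emph{units of level $n$}, lengths are divided by $\ell^n$, vorticities are divided by $\Lambda^n$, and time is $\tau=\Lambda^nt$. The equations are invariant under this change.

Constants $C$ depend only on $V$ and $\Lambda$, while $C_\ell$ may also depend on $\ell$ and $p$. The symbol $o(1)$ refers to $\ell\to0$. It is uniform in $p,g,N,\chi,n$ and time, provided $\beta$ is sufficiently small in terms of $\ell$ and $p$.

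\begin{lem}\label{lem:kin}
Let $\ell$ be small, and let $\beta$ be small in terms of $\ell$ and $p$. There is $t_g>0$, independent of $N$ and $\chi$, such that the following holds in the units of each level $n\le N$, whenever $\tau\le\Lambda^2L$ and $t\le t_g$.
\begin{enumerate}[i)]
\item $|u_g(x)-u_g(z)|\le h_n\max(|x-z|,1)$ for all $x$, with a constant $h_n$ satisfying $h_n\tau\le C_\ell\beta$.
\item If $X$ is a trajectory starting in $B_{2D}$, or if $X=c_n$, then $|X(\tau)-z(\tau)-X(0)|\le CL$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $r_0$ such that the expression in \eqref{eq:morrey} is at most $\beta$ for $r\le r_0$. Split the background into the parts $g_1$ and $g_2$ which start inside and outside $B_{r_0}$.

In the original units, $u$ is bounded independently of $N$ and $\chi$. Hence $g_2$ stays outside $B_{r_0/2}(z)$ for a short time. During this time, $K*g_2$ is Lipschitz on $B_{r_0/4}(z)$ and bounded everywhere. So
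\[
|K*g_2(x)-K*g_2(z)|\le C_g|x-z|\qquad\text{for all }x,
\]
with $C_g$ independent of $N$ and $\chi$. We take $t_g$ so small that this holds on $[0,t_g]$ and that $C_gt_g\le\beta$.

Since $\alpha<2/p$, the initial function $g_1$ satisfies $r^\alpha(\fint_{B_r}|g_1|^p)^{1/p}\le\beta$ for all $r>0$. This bound takes the same form in the units of level $n$, which we use from now on. The continuous function
\[
b(\tau)=\sup_{r\ge1}\,r^\alpha\Big(\fint_{B_r(z(\tau))}|g_1(\tau)|^p\Big)^{1/p}
\]
thus satisfies $b(0)\le\beta$. Let $r\ge1$ and $|x-z|\le r$. Apply H\"older's inequality on $B_{2r}(z)$, using $p>2$, and the bound $|\nabla K(y)|\le C|y|^{-2}$ on the dyadic annuli outside. This gives
\[
|K*g_1(x)-K*g_1(z)|\le C_p\,r\,b(\tau)\sum_{j\ge0}(2^jr)^{-\alpha}\le C_\ell\,r\,b(\tau).
\]
For the levels we have $\|u_k\|_{L^\infty}\le C(\Lambda\ell)^{k-n}$. If $k=n-j<n$, then \eqref{eq:LL} also gives
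\[
|u_k(x)-u_k(z)|\le C\Lambda^{-j}(1+j|\log\ell|)\,r.
\]
Summing, we find that as long as $b\le1$,
\[
|u(x)-u(z)|\le(C_\ell+C_g\Lambda^{-n})\max(|x-z|,1).
\]
Along any trajectory, $\max(|X-z|,1)$ therefore changes by at most the factor $R=\exp(C_\ell\Lambda^2L+1)$. In particular, all particles in $B_r(z(\tau))$ started in $B_{Rr}$, so that $b(\tau)\le R\beta$. If $R\beta<1$, this persists by continuity. We obtain i) with $h_n=C_\ell\beta+C_g\Lambda^{-n}$.

We prove ii) by induction on $n$. Let $k<n$. In its own units, level $k$ lies within $CL$ of $z+D$. It is thus at distance at least $D/2$ from $B_{3D\ell}(z)$. In the units of level $n$, this yields
\[
|\nabla u_k|\le C\Lambda^{k-n}D^{-2}\qquad\text{on }B_{3D}(z).
\]
The levels $k\ge n$ have total velocity at most $C$. Hence $|\dot X-\dot z|\le C+3Dh_n$ while $X\in B_{3D}(z)$. By i), the integral of this bound is at most $CL<D$ if $\beta$ is small. This proves ii), with a constant that does not depend on the step of the induction.
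\end{proof}

From now on we only consider times $t\le t_g$. In the units of level $n$, Lemma \ref{lem:kin} applied to the levels $n+1$ and $n+2$ shows that
\begin{equation}\label{eq:clusters}
\begin{aligned}
&\text{the levels $k\ge n+1$ lie in $B_{3D\ell}(z)$}&&\text{for }\tau\le\Lambda L,\\
&\text{the levels $k\ge n+2$ lie in $B_{3D\ell^2}(z)$}&&\text{for }\tau\le L .
\end{aligned}
\end{equation}
For $\tau\le\Lambda L$, the other levels therefore act on level $n$ through the smooth divergence-free field
\[
F_n(\tau,y)=\sum_{k\ne n}\big(u_k(\tau,c_n+y)-u_k(\tau,c_n)\big),\qquad|y|\le D/2 .
\]
Its derivatives of orders $1$ to $4$ are bounded by $CD^{-2}$.

We regard $\omega_n$ as a function of $y=x-c_n$ in the units of level $n$. Because of the background, it need not satisfy any useful derivative bounds. We compare it with the smooth solution $\tilde\omega_n$ of
\begin{equation}\label{eq:model}
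\partial_\tau\tilde\omega_n+(K*\tilde\omega_n+F_n)\cdot\nabla\tilde\omega_n=0,\qquad\tilde\omega_n(0)=\omega_n(0).
\end{equation}
The velocity in \eqref{eq:model} is at most $C$. So $\tilde\omega_n$, like $\omega_n$, stays in $B_{CL}\subset B_{D/2}$ for $\tau\le\Lambda L$.

\begin{lem}\label{lem:model}
If $\beta$ is small in terms of $\ell$ and $p$, the flows transporting $\omega_n$ and $\tilde\omega_n$ differ by at most $\ell^{10}$ on the initial support, for $\tau\le\Lambda L$. In particular, for Lipschitz functions $\psi$,
\[
\Big|\int\psi\,(\omega_n-\tilde\omega_n)\,dy\Big|\le C\ell^{10}\|\nabla\psi\|_{L^\infty(B_{CL})} .
\]
\end{lem}

\begin{proof}
The function $\omega_n$ is transported by $K*\omega_n+F_n+u_g(c_n+\cdot)-u_g(c_n)$. By \eqref{eq:LL} and Lemma \ref{lem:kin}, the maximal distance $d$ between the two flows satisfies
\[
d(\tau)\le C_\ell\beta+C\int_0^\tau m(d(s))\,ds.
\]
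By Osgood's lemma, it tends to zero with $\beta$, uniformly for $\tau\le\Lambda L$.
\end{proof}

This fixes $\beta$. The background will not enter the estimates again.

\subsection{Transfer from one level to the next}

Let $w_n=\tilde\omega_n-V$ and $q_n=Q[\tilde\omega_n]$, and put $q_{N+1}=0$. Let $G_n$ be the function $G$ of Lemma \ref{lem:forced} for \eqref{eq:model}. Here $a_0=0$ if $n<N$, and $a_0=e^{i\chi-\lambda L}$ if $n=N$. Each of these functions is evaluated in the time of its own level.

We first show that no level leaves equilibrium much before its time $L$.

\begin{lem}\label{lem:upper}
There is $\tau_0>0$, depending only on $V$ and $\Lambda$, such that for small $\ell$, all $n\le N$ and $\tau\le L-\tau_0$,
\begin{gather}
G_n(\tau)\le\delta_0e^{\tau-L+\tau_0},\label{eq:U1}\\
\|F_n(\tau)-\eps S_{q_{n+1}(\Lambda\tau)}\|_{C^4(B_2)}\le o(1)\Big(\eps|q_{n+1}(\Lambda\tau)|+e^{\tau/\Lambda-L}+\frac{e^{\tau-L}}{L}\Big).\label{eq:U2}
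\end{gather}
Moreover, for $0\le L+\sigma\le\Lambda L$,
\begin{equation}\label{eq:U3}
|q_n(L+\sigma)|\le C\begin{cases}e^{\sigma+\tau_0},&\sigma\le-\tau_0,\\(1+\sigma+\tau_0)^2,&\sigma\ge-\tau_0.\end{cases}
\end{equation}
\end{lem}

\begin{proof}
In this proof, $C$ does not depend on $\tau_0$, but $o(1)$ may. If $\delta_0e^{\tau_0}>1$, then \eqref{eq:U1} holds strictly at $t=0$. Suppose that, up to some time $t$ in the original units, \eqref{eq:U1} holds for every level within its range $\tau\le L-\tau_0$. We derive the other two estimates up to this time and then improve \eqref{eq:U1}.

Lemma \ref{lem:forced} gives $\|w_n\|_{H^4}\le CG_n$, which proves the first line of \eqref{eq:U3}. The second line holds because $\tilde\omega_n$ is supported in $B_2$ at time $L-\tau_0$ and moves with bounded speed. To prove \eqref{eq:U2}, we consider three groups of levels.

\emph{The levels $k<n$.} These are at their own time $\Lambda^{k-n}\tau\le\tau/\Lambda$. The vortex $V$ has no exterior field, so only $w_k$ and the error from Lemma \ref{lem:model} contribute. The derivatives of $u_k$ of orders $1$ to $4$ on $B_{D/2}(c_n)$ are thus bounded by
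\begin{equation}\label{eq:anc}
C\Lambda^{k-n}D^{-2}\big(e^{\tau_0}e^{\tau/\Lambda-L}+\ell^{10}\big).
\end{equation}
By \eqref{eq:sizes}, the sum over $k<n$ is $o(1)e^{\tau/\Lambda-L}$.

\emph{The levels $k\ge n+2$.} Their total circulation vanishes and their total $L^1$ norm is at most $C\ell^4$. By \eqref{eq:clusters}, they lie in a disc of radius $3D\ell^2$ at distance comparable to $D$. They contribute $O(\ell^6)=o(e^{-L})$.

\emph{The level $n+1$.} We first bound $P=P[\tilde\omega_{n+1}]$ up to its time $\Lambda\tau$. It vanishes initially, and its derivative is $\int F_{n+1}\tilde\omega_{n+1}$. All levels $k\le n$ are still within the range of \eqref{eq:U1}. As in \eqref{eq:anc}, they contribute at most $Ce^{\tau_0}LD^{-2}e^{\tau-L}$ to $F_{n+1}$ on $B_{CL}$. The levels $k\ge n+2$ contribute at most $C\ell^3$, again because their circulation vanishes. Integration over a time at most $\Lambda L$ gives
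\[
|P(\Lambda\tau)|\le C\big(e^{\tau_0}e^{\tau-L}+L\ell^3\big).
\]
In the units of level $n$, let $Z=c_n-c_{n+1}$. Lemma \ref{lem:kin} gives $Z=D+O(L)$. By Lemma \ref{lem:model} and a Taylor expansion in $\ell y'$,
\begin{align*}
\overline{u_{n+1}(c_n+y)}&=\frac{\Lambda\ell^2}{2\pi i}\int\frac{\omega_{n+1}(\Lambda\tau,y')}{y+Z-\ell y'}\,dy'\\
&=\frac{\Lambda}{2\pi i}\Big(\frac{\ell^3P(\Lambda\tau)}{(y+Z)^2}+\frac{\ell^4q_{n+1}(\Lambda\tau)}{(y+Z)^3}\Big)+O(\ell^5L^3)
\end{align*}
in $C^4(B_2)$. The term with $P$ and the remainder are $o(1)(e^{-L}+L^{-1}e^{\tau-L})$. Moreover,
\[
(y+Z)^{-3}-Z^{-3}=-3D^{-4}(y+o(1))\qquad\text{in }C^4(B_2).
\]
After subtracting its value at $y=0$, the term with $q_{n+1}$ is therefore $i\eps q_{n+1}(y+o(1))$. This proves \eqref{eq:U2}.

By \eqref{eq:gamma}, the number $\eps e^{L(1-1/\Lambda)}$ is a constant. Substituting $\Lambda s=L+\sigma$ and using \eqref{eq:U3}, we get
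\begin{equation}\label{eq:kickbound}
\eps\int_0^\tau e^{L-s}|q_{n+1}(\Lambda s)|\,ds=C\int_{-L}^{\Lambda\tau-L}e^{-\sigma/\Lambda}|q_{n+1}(L+\sigma)|\,d\sigma\le Ce^{\tau_0/\Lambda}.
\end{equation}
Furthermore,
\begin{equation}\label{eq:rest}
\int_0^Le^{L-s}\Big(e^{s/\Lambda-L}+\frac{e^{s-L}}{L}\Big)\,ds\le C .
\end{equation}
Hence $e^{L-\tau}G_n(\tau)\le1+Ce^{\tau_0/\Lambda}+o(1)$. Fix $\tau_0$ with $2+Ce^{\tau_0/\Lambda}<\delta_0e^{\tau_0}$. Then \eqref{eq:U1} holds strictly for small $\ell$, and continuity in $t$ finishes the proof.
\end{proof}

Let $n_0$ be any integer such that $\Lambda^{2-n_0}L\le t_g$, and let $N>n_0$. For the levels $n\ge n_0$, the restriction $t\le t_g$ is then void. We define their amplitudes by
\[
A_n=e^{\lambda L/2}\,\fa\big(w_n(L/2)\big),
\]
and the map $\Gamma:\C\setminus\{0\}\to\C\setminus\{0\}$ by
\[
\Gamma(e^{i\vartheta+\lambda s})=\gamma\,e^{-i\vartheta+\lambda s/\Lambda},\qquad\vartheta,s\in\R.
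\]
Note that $|\Gamma(A)|=|A|^{1/\Lambda}$, and that $\Gamma$ reverses the winding number of every loop.

\begin{lem}\label{lem:transfer}
We have $A_N=e^{i\chi}+o(1)$. If $n_0\le n\le N$ and $\frac12\le|A_n|\le2$, then for each fixed $\sigma\in\R$,
\begin{equation}\label{eq:conv}
q_n(L+\sigma)=Q_{A_n}(\sigma)+o(1),\qquad P[\tilde\omega_n(L+\sigma)]=o(1).
\end{equation}
If in addition $n>n_0$, then $A_{n-1}=\Gamma(A_n)+o(1)$.
\end{lem}

\begin{proof}
Insert \eqref{eq:U2} into \eqref{eq:amp}, and use \eqref{eq:U1}, \eqref{eq:kickbound} and \eqref{eq:rest}. For $n_0\le k\le N$ and $\tau\le L-\tau_0$, this gives
\begin{equation}\label{eq:formula}
e^{\lambda(L-\tau)}\fa(w_k(\tau))=e^{\lambda L}a_0+\frac{\gamma}{\CalK(\lambda/\Lambda)}\int_{-L}^{\Lambda\tau-L}e^{-\lambda\sigma/\Lambda}q_{k+1}(L+\sigma)\,d\sigma+O(e^{\tau-L})+o(1).
\end{equation}
Taking $k=N$ and $\tau=L/2$ proves the first claim.

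For the other claims it suffices, by \eqref{eq:equiv}, to consider a sequence of configurations with $\ell\to0$ and $A_n\to A\ne0$. By \eqref{eq:U3}, the part of the integral in \eqref{eq:formula} over $\sigma\ge\Lambda L/2-L$ is $o(1)$. Comparing the times $L/2$ and $L+\sigma$, we obtain for fixed $\sigma\le-\tau_0$ that
\begin{equation}\label{eq:lead}
e^{-\lambda\sigma}\fa(w_n(L+\sigma))=A_n+O(e^\sigma)+o(1).
\end{equation}
For these $\sigma$, the function $w_n(L+\sigma)$ is supported in $\A$ and bounded by $Ce^\sigma$ in $H^4$. Its time derivative is bounded in $H^3$, and $F_n\to0$ on bounded sets. A subsequence therefore converges in $H^3$, locally uniformly in $\sigma\le-\tau_0$, and the limit of $\tilde\omega_n$ solves \eqref{eq:euler}. By \eqref{eq:lead} and Lemma \ref{lem:ancient}, this limit is $W_A$.

On bounded intervals of later times, the supports stay bounded. The difference $v=\tilde\omega_n(L+\cdot)-W_A$ is transported by the velocity in \eqref{eq:model}, with source $-(K*v+F_n)\cdot\nabla W_A$. Gronwall's inequality gives $v\to0$ in $L^2$. This proves \eqref{eq:conv}.

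Finally, take $k=n-1$ and $\tau=L/2$ in \eqref{eq:formula}. The bound \eqref{eq:U3} permits dominated convergence. By \eqref{eq:equiv}, the limit of $A_{n-1}-o(1)$ has, along a subsequence on which $\gamma$ converges, the value
\[
\frac{\gamma}{\CalK(\lambda/\Lambda)}\int_\R e^{-\lambda\sigma/\Lambda}Q_A(\sigma)\,d\sigma=\gamma\,e^{-i\vartheta+\lambda s/\Lambda}=\Gamma(A),
\]
where $A=e^{i\vartheta+\lambda s}$ and $\gamma$ stands for its limit.
\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{thm:main}
There is $\alpha_0\in(0,1)$ such that, for every $0<\alpha<\alpha_0$, the array \eqref{eq:array} with $\ell=\Lambda^{-1/\alpha}$ has the following property. For each $2<p<2/\alpha$ there is $\beta>0$ such that
\[
\win=g+\kappa\,\varpi(\cdot-x_0)
\]
is wild whenever $g\in X^p$, $x_0\in\R^2$ and $\kappa\in\R\setminus\{0\}$ satisfy
\begin{equation}\label{eq:cond}
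\limsup_{r\to0}\,r^\alpha\Big(\fint_{B_r(x_0)}|g|^p\Big)^{1/p}<\beta|\kappa| .
\end{equation}
More precisely, for every $T>0$ there is a family of solutions with datum $\win$, indexed by the unit circle, no two of which agree on $[0,T]$.
\end{thm}

\begin{proof}
We may assume $x_0=0$ and $\kappa=1$. For this we translate, rescale time and, if $\kappa<0$, use the symmetry $\omega(t,x)\mapsto-\omega(t,\bar x)$ together with $\varpi(\bar x)=\varpi(x)$. Then \eqref{eq:cond} becomes \eqref{eq:morrey}.

By Lemma \ref{lem:ancient}, we can fix $\sigma_*\le-\tau_0$ such that $Q_1$ has no zeros in $(-\infty,\sigma_*+1]$. This number does not depend on $\ell$. Let $\ell$ be small. Choose $n_0$ as above and so large that
\[
t_*:=\Lambda^{-n_0}(L+\sigma_*)\le T.
\]

\emph{Step 1: The winding number.} Fix $N>n_0$. The Yudovich flow depends continuously on $\chi$, and hence so do $c_n$, $F_n$, $\tilde\omega_n$ and $A_n$. By Lemma \ref{lem:transfer}, the loop $\chi\mapsto A_N$ lies in the annulus $\frac12\le|A|\le2$ and has winding number $1$.

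If the loop $A_n$ lies in this annulus, then $0.9\le|\Gamma(A_n)|\le1.1$. For small $\ell$, Lemma \ref{lem:transfer} also gives $|A_{n-1}-\Gamma(A_n)|\le0.1$. The loop $A_{n-1}$ therefore lies in the same annulus and has the opposite winding number. By induction, $A_{n_0}$ lies in the annulus and has winding number $\pm1$, however large $N$ is.

\emph{Step 2: An observable.} In the units of level $n_0$ and at time $t_*$, put
\[
\CalO=\int(x-c)^2\,\omega_{n_0}\,dx,\qquad c=\frac{\int x\,|\omega_{n_0}|\,dx}{\int|\omega_{n_0}|\,dx}.
\]
This quantity is translation invariant. In the frame centred at $c_{n_0}$, the function $\omega_{n_0}$ is supported in $B_3$ and has zero integral. Thus $\CalO=Q[\omega_{n_0}]-2cP[\omega_{n_0}]$ with $|c|\le3$. Lemma \ref{lem:model}, \eqref{eq:conv} and \eqref{eq:equiv} give
\[
\CalO=e^{-i\vartheta}Q_1(\sigma_*+s)+o(1),\qquad\text{where }A_{n_0}=e^{i\vartheta+\lambda s},\quad|s|\le\log2 .
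\]
For small $\ell$, it follows that $|\CalO|\ge c_0$ for some $c_0>0$ independent of $N$ and $\chi$, and that the loop $\chi\mapsto\CalO$ has winding number $\pm1$. For every $\xi\in\C$ with $|\xi|=1$, there is consequently a phase $\chi_N$ such that $\CalO\in[c_0,\infty)\,\xi$.

\emph{Step 3: The limit.} The data \eqref{eq:data} with $\chi=\chi_N$ converge to $g+\varpi$ in $X^p$. By Theorem \ref{thm:classical}, a subsequence of the solutions converges to a solution $\omega^\xi$ with this datum. The components $\omega_{n_0}$ converge to the function obtained by transporting $V_{n_0}$ with the velocity of $\omega^\xi$. Their supports stay in a fixed ball up to time $t_*$, since the velocities are uniformly bounded. Hence $\CalO$ passes to the limit and still lies in $[c_0,\infty)\,\xi$.

By uniqueness for the linear transport equation, the limiting value of $\CalO$ is determined by the restriction of $\omega^\xi$ to $[0,t_*]$. Different values of $\xi$ therefore give different restrictions.
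\end{proof}

At a Lebesgue point of $|g|^p$, the left-hand side of \eqref{eq:cond} vanishes. Given $p$, we choose $\alpha<\min(\alpha_0,2/p)$ and obtain I).

\section{Statistical solutions of the Euler equations for typical data}\label{sec:stat}

Let $\CalN^p_T$ be the set of all $\win\in X^p$ for which $\CalS_T(\win)$ has more than one element. The set of wild data is $\CalN^p=\bigcap_{k\in\mathbb N}\CalN^p_{1/k}$. The following lemma is the argument of \cite{Gal} in our setting.

\begin{lem}\label{lem:borel}
The sets $\CalN_T^p$ and $\CalN^p$ are Borel and meagre in $X^p$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:classical}, the diameter of $\CalS_T(\win)$ is upper semicontinuous in $\win$ and vanishes on the dense set of bounded data. The sets on which it is at least $1/k$ are therefore closed and nowhere dense.
\end{proof}

This smallness disappears if category is replaced by measure, or if $L^p$ is replaced by weak $L^p$.

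\begin{thm}\label{thm:typical}
\begin{enumerate}[i)]
\item For every $2<p<\infty$, the set $\CalN^p$ is prevalent in $X^p$.
\item There is $s_0<\infty$ such that, for every $s_0<s<\infty$, the wild data contain an open and dense subset of $L^1\cap L^{s,\infty}$. The corresponding solutions are bounded in $L^1\cap L^{s,\infty}$.
\end{enumerate}
\end{thm}

\begin{proof}
For i), choose $\alpha<\min(\alpha_0,2/p)$. Let $\nu$ be the law of $\varpi(\cdot-x_0)$, where $x_0$ is uniformly distributed on the unit disc. Translations are continuous in $X^p$, so $\nu$ has compact support. For each $g\in X^p$, almost every $x_0$ is a Lebesgue point of $|g|^p$, and Theorem \ref{thm:main} applies.

For ii), let $s_0=\max(3,2/\alpha_0)$, and use Theorem \ref{thm:main} with $\alpha=2/s$ and $p=3$. We have $\varpi\in L^1\cap L^{s,\infty}\subset X^3$, and for every ball $B_r(x_0)$,
\[
r^\alpha\Big(\fint_{B_r(x_0)}|h|^3\Big)^{1/3}\le C_s\|h\|_{L^{s,\infty}} .
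\]
For fixed $x_0$ and $\kappa$, condition \eqref{eq:cond} therefore defines an open set of data $\win$ in $L^1\cap L^{s,\infty}$. The union of these sets is dense. Indeed, it contains $g+\kappa\varpi(\cdot-x_0)$ for any $g$ in this space, any Lebesgue point $x_0$ of $|g|^3$ and arbitrarily small $\kappa$. The solutions are equimeasurable with their data, which gives the last claim.
\end{proof}

We now pass from individual data to ensembles.

\begin{lem}\label{lem:select}
Let $\mu$ be a Borel probability measure on $X^p$. If $\mu(\CalN^p_T)=0$, there is exactly one trajectory statistical solution on $[0,T]$ with initial distribution $\mu$. If $\mu(\CalN_T^p)>0$, there are two such solutions $\rho^\pm$ with $\rho^+_t\ne\rho^-_t$ for some $t\le T$.
\end{lem}

\begin{proof}
Consider the functionals
\[
J(\omega)=\arctan\int\psi\,\omega(t)\,dx,
\]
where $t\in[0,T]$ is rational and $\psi$ runs through a countable dense subset of $C_0(\R^2)$. They are bounded and continuous on $C([0,T];X^p)$, and they separate its points. By the measurable maximum theorem \cite[Theorem 18.19]{AB}, each $J$ admits Borel selections $\Sigma^+$ and $\Sigma^-$ of $\CalS_T$ which maximize and minimize it. The images $\rho^\pm$ of $\mu$ under $\Sigma^\pm$ are trajectory statistical solutions.

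If $\mu(\CalN^p_T)=0$, every trajectory statistical solution satisfies $\omega=\Sigma^+(\omega(0))$ almost surely and hence equals $\rho^+$. Otherwise, there is a $J$ for which $J\circ\Sigma^+>J\circ\Sigma^-$ on a set of positive measure. Then $\int J\,d\rho^+>\int J\,d\rho^-$, and $J$ depends on a single time.
\end{proof}

\begin{thm}\label{thm:stat}
Let $2<p<\infty$, and let $\varpi$ be as in Theorem \ref{thm:main} with $\alpha<\min(\alpha_0,2/p)$.
\begin{enumerate}[i)]
\item Let $\mu_0$ be any Borel probability measure on $X^p$. For almost every $x_0\in\R^2$ and every $\kappa\ne0$, the translate $\mu$ of $\mu_0$ by $\kappa\varpi(\cdot-x_0)$ satisfies $\mu(\CalN^p)=1$.
\item There are centred Gaussian measures $\mu$ on $X^p$ with full support and $\mu(\CalN^p)=1$.
\end{enumerate}
For each such $\mu$ and every $T>0$, there are two trajectory statistical solutions on $[0,T]$ with initial distribution $\mu$ and different time marginals. If $\mu$ has a finite second moment, its statistical solution in phase space is therefore not unique either.
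\end{thm}

\begin{proof}
The pairs $(g,x_0)$ for which the left-hand side of \eqref{eq:cond} vanishes form a Borel set. For each $g$, it contains $(g,x_0)$ for almost every $x_0$. By Fubini's theorem, for almost every $x_0$ it contains $(g,x_0)$ for $\mu_0$-almost every $g$. Theorem \ref{thm:main} now gives i).

For ii), let $\mu_0$ be a centred Gaussian measure with full support, and choose $x_0$ as in i). Let $\mu$ be the law of $g+\kappa\varpi(\cdot-x_0)$, where $g$ has law $\mu_0$ and $\kappa$ is an independent standard normal variable. Then $\mu$ is a centred Gaussian measure with full support, and $\mu(\CalN^p)=1$ because $\kappa\ne0$ almost surely.

The final statements follow from Lemma \ref{lem:select}.
\end{proof}

\begin{remark}
\begin{enumerate}[i)]
\item The velocity $K*\varpi$ is bounded and compactly supported. Adding it preserves both finite kinetic energy and the radial-energy decomposition used in \cite{WW}.
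\item We do not treat $1<p\le2$. In that range the background velocity may be unbounded, and Lemma \ref{lem:kin} is not available. We also leave open whether $s_0$ can be lowered to $2$.
\item The measures in Theorem \ref{thm:stat} charge vorticities with a singularity of power type. The theorem does not decide uniqueness for spatially homogeneous Gaussian fields. Nor does it decide whether vanishing viscosity with a fixed datum selects one of our solutions.
\end{enumerate}
\end{remark}

\end{document}
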